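# Uniqueness of weak Schrödinger map flows to Kähler manifolds with large data in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schrödinger map flow from $\mathbb R^2$ to any compact Kähler manifold has, for every datum in the energy space, exactly one global weak solution with non-increasing energy. No smallness, symmetry or space-time integrability is assumed. The solution is strongly continuous and conserves energy away from finitely many times. For a general target the equation is not a conservation law, and high frequencies act on low ones through a source at the forbidden endpoint of the Strichartz estimates. We leave this endpoint by a normal form along the heat flow, and then sum over scales by a stopping time argument.

## 1. Introduction

Let $(\mathcal N,J,h)$ be a compact Kähler manifold, isometrically embedded in $\mathbb R^N$. The Schrödinger map flow (SMF) on the plane is
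$$\partial_tu=J\nabla_l\partial_lu,\qquad u(0)=u_0, \tag{1.1}$$
with summation over $l=1,2$. Extend $J(y)$ by zero on the normal space at $y\in\mathcal N$. Then (1.1) reads
$$\partial_tu=\partial_l\big(J(u)\partial_lu\big)-\big(\partial_lJ(u)\big)\partial_lu . \tag{1.2}$$
The last term is normal to $\mathcal N$, because $\nabla J=0$. Equation (1.2) makes sense as soon as the energy
$$E(u)=\frac12\int_{\mathbb R^2}|\nabla u|^2dx$$
is finite. Both (1.2) and $E$ are invariant under $u\mapsto u(\lambda^2t,\lambda x)$.

Let us recall earlier work on the Cauchy problem. For $\mathcal N=\mathbb S^2$, global weak solutions were constructed by Sulem–Sulem–Bardos [27]. Smooth local solutions for general targets are due to Ding–Wang [5] and McGahagan [16]. Global regularity at small energy was proved by Bejenaru–Ionescu–Kenig–Tataru [1] for $\mathbb S^2$, and by Li [14] for all compact Kähler targets; see also Dodson–Marzuola [7]. For large data there are continuation criteria [3, 8, 24], and blow-up does occur [13, 17, 18]. Wei [31] recently disproved the scattering part of the threshold conjecture of [29].

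Uniqueness has so far required one of three things:

- more regularity, the best result being $H^2$ (Shimizu [23], see also [25]);
- comparison with a smooth solution [10, 15];
- restriction to limits of smooth solutions [1, 14].

For the harmonic map heat flow on surfaces the picture is complete. Struwe [26] constructed a global solution with finitely many singular times. Freire [11], after Rivière [20] at small energy, proved that it is the only weak solution with non-increasing energy. We prove the same for SMF, which has no smoothing effect.

### 1.1. Main results

A *weak solution* on an interval $I$ is a map $u:I\times\mathbb R^2\to\mathcal N$ with $\nabla u\in L^\infty_{\rm loc}(I;L^2)$ which solves (1.2) in distributions. Then $\partial_tu\in L^\infty_{\rm loc}H^{-2}$, and we take the representative for which $u(t)-u(t_0)$ is continuous in $L^2$. For $Q\in\mathcal N$ let $H^k_Q$ be the set of maps with $u-Q\in H^k$, and let $\mathcal H_Q=\bigcap_kH^k_Q$.

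**Theorem 1.1.** *Let $\mathcal N$ be a compact Kähler manifold and let $u_0\in H^1_Q$. There is exactly one weak solution $u$ on $[0,\infty)$ with $u(0)=u_0$ and non-increasing energy. There are finitely many times $0=T_0<\dots<T_m<T_{m+1}=\infty$ with the following properties.*

1. *On each $[T_j,T_{j+1})$ the map $u$ is continuous in $H^1_Q$, its energy is constant, and $\nabla u\in L^4_{\rm loc}L^4_x$.*
2. *At each of $T_1,\dots,T_m$ the energy drops by more than a constant $\epsilon_*(\mathcal N,E(u_0))>0$.*
3. *If $u_0\in\mathcal H_Q$, then $u\in C([0,T_1);\mathcal H_Q)$.*

**Theorem 1.2.** *For each $E$ there is $\epsilon_*=\epsilon_*(\mathcal N,E)>0$ with the following property. Two weak solutions on $[0,T)$ with the same datum coincide, provided that each has energy at most $E$ and satisfies*
$$\limsup_{t'\downarrow t}E(u(t'))\le E(u(t))+\epsilon_*\qquad\text{for all }t. \tag{1.3}$$
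*In particular, weak solutions with $\nabla u\in C_tL^2$ are unique, and so are all weak solutions of sufficiently small energy.*

**Remark 1.1.** Condition (1.3) cannot be omitted. The solutions of [17] lose energy $4\pi$ at their blow-up time $T$. Thus $-u(T-t)$ is a weak solution into $\mathbb S^2$ whose energy jumps upward at $t=0$. It differs from the solution of [27] with the same datum, whose energy never exceeds the initial one.

**Remark 1.2.** At small energy no drop is possible, so Theorem 1.1 contains the global regularity theorems of [1, 14] in dimension two. We do not decide for which data $m=0$. The regularity part of the threshold conjecture remains open.

### 1.2. Caloric gauge and heat flows

Let $v(s,t,x)$ be the harmonic map heat flow with $v(0)=u(t)$. Following Tao [28], we use a unitary frame of $v^*T\mathcal N$ which is parallel in $s$. In this frame $J$ is multiplication by $i$. Let $\psi_\alpha$ be the components of $\partial_\alpha v$, and let $D_\alpha=\partial_\alpha+A_\alpha$. Put $\tau=\psi_s=D_l\psi_l$. Then
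$$D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad [D_\alpha,D_\beta]=R(\psi_\alpha,\psi_\beta),\qquad\partial_sA_\alpha=R(\tau,\psi_\alpha). \tag{1.4}$$
Each of $\psi_t,\psi_l,\tau$ solves $\partial_sX=\mathcal JX$, where $\mathcal JX=D_lD_lX+R(X,\psi_l)\psi_l$. The *Schrödinger tension field* $Z=\psi_t-i\tau$ therefore satisfies
$$\partial_sZ=\mathcal JZ+\mathcal C,\qquad \mathcal C=R(i\tau,\psi_l)\psi_l-iR(\tau,\psi_l)\psi_l, \tag{1.5}$$
$$D_t\tau=i\mathcal J\tau+\partial_sZ. \tag{1.6}$$
The curvature has type $(1,1)$. Hence $\mathcal C=\mathcal G(\psi_l,\psi_l,\tau)$ for a tensor $\mathcal G$ which is symmetric and complex bilinear in the first two slots and antilinear in the third.

### 1.3. Overview of the proof

**Step 1** (Section 3). We run the heat flow from a weak solution and show that $Z\to0$ in $L^1_x$ as $s\to0$.

**Step 2** (Section 4). We perform a normal form on the source $\mathcal C$.

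**Step 3** (Section 5). We prove frequency envelope bounds for (1.6), with the remainder of the normal form as a forcing term.

**Step 4** (Section 6). We control the forcing by stopping times. Thus every weak solution with little energy at high frequency obeys the Strichartz estimates.

**Step 5** (Section 7). We compare two solutions at heat time $s$ and let $s\to0$.

### 1.4. Main ideas

For a weak solution, the Strichartz norm at frequency $2^k$ is known only on time intervals of length $4^{-k}$. A bootstrap in time is therefore unavailable. We use instead quantities which are additive in time. Interpolation with the energy makes all inequalities between them linear, with small coefficients. The a priori growth of these quantities is $4^k$, and the action of high frequencies on low ones must beat it.

For a general target this fails in two ways. First, in terms of the quartic quantity $F_k$ defined below, $Z$ has size $F_k^{1/2}$ in $L^1_x$. This corresponds to a forcing in $L^2_tL^1_x$, which is forbidden in dimension two. The normal form replaces the exponent $1/2$ by some $\theta>1/2$. It must be confined to a window of $L$ dyadic scales, since a map in $H^1$ can travel an unbounded distance across scales. The window gains $2^{-L/2}$ and costs only $e^{C\epsilon^2L}$.

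Second, the remaining source is the same at all lower frequencies, with no decay. We sum its effect by using that each frequency responds in proportion to its own energy.

The bilinear estimates come from the virial identity of Planchon–Vega [19], used for SMF in [6, 24, 30]. The variation norms are those of Koch–Tataru [12]. Normal forms go back to Shatah [22]. The comparison of two maps along geodesics follows [16, 25].

**Notations.** Implicit constants depend on $\mathcal N$ and $E$, and $\epsilon$ is small in terms of them. The absolute constants $p\in(2,\frac83)$ and $\gamma\in(\frac14,\frac12)$ are fixed in Section 5.1. We write $\|\cdot\|_b$ for the norm of $L^b_x$.

The Littlewood–Paley projections $P_k$, $k\ge0$, are inhomogeneous, with $P_0=P_{\le0}$. We let $\tilde P_k$ be a slight enlargement of $P_k$. Put $K_k(x)=4^k\langle2^kx\rangle^{-3}$ and $s_k=4^{-k}$. A heat time $s$ is *at level $k\ge1$* if $s_k\le s\le s_{k-1}$.

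For $f\ge0$, $\bar f$ denotes an *average* $(m*f^2)^{1/2}$, where $m$ is a positive measure on $\mathbb R^2$ of bounded mass, independent of $t$. The measure may change from line to line. Averages of averages, and summable combinations of averages, are bounded by averages. Moreover
$$\|\bar f\|_b\lesssim\|f\|_b\quad(b\ge2),\qquad\|\bar f\,\bar g\|_{L^2_{t,x}}\lesssim\sup_y\|f(\cdot-y)g\|_{L^2_{t,x}}.$$

## 2. Preliminaries

Let $T\le1$. Let $\mathcal A_1=0$, and let $\mathcal A_2(t,x)$ be skew-Hermitian. Assume that $\mathcal A_2$, $\partial_t\mathcal A_2$ and all their $x$-derivatives are bounded. Assume also that $|\mathcal A_2|\le r(x_2)$, where $r\in L^1$ has bounded derivatives. Put
$$\mathbb D_l=\partial_l+\mathcal A_l,\qquad\mathcal L=\partial_t-i\mathbb D_l\mathbb D_l,$$
and let $S(t)$ be the unitary propagator of $\mathcal L$. The kernel formula for a commutator gives
$$|[P,\mathcal L]z|\lesssim K_k*|z| \tag{2.1}$$
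whenever $P$ has a Schwartz kernel at scale $2^{-k}$.

### 2.1. Linear estimates

**Lemma 2.1.** *If $\frac1a+\frac1b=\frac12$ and $a>2$, then $\|S(t)z_0\|_{L^a_tL^b_x}\lesssim\|z_0\|_2$.*

*Proof.* We use a positive commutator as in Doi [9], with the pseudodifferential calculus in $x_2$. Let
$$\Theta=(1-\partial_2^2)^{1/4},\qquad\Sigma=\partial_2\Theta^{-1},\qquad\Gamma=m(x_2)\partial_2\Theta^{-2},\quad m'=r.$$
The operator $\Gamma$ is bounded. Modulo bounded operators,
$$\mathbb D_l\mathbb D_l=\Delta+2\Theta\mathcal A_2\Sigma,\qquad[\mathbb D_l\mathbb D_l,\Gamma]=-2\Sigma^*r\Sigma .$$
Differentiating $\langle\Gamma Sz_0,Sz_0\rangle$ in time gives $\|r^{1/2}\Sigma Sz_0\|_{L^2_{t,x}}\lesssim\|z_0\|_2$.

The same bound holds for $e^{it\Delta}$. For that flow we may replace $\Sigma$ by $\Theta$, since the Hilbert transform in $x_2$ commutes with it. By duality, the free Strichartz estimate and the Christ–Kiselev lemma [2], the map
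$$G\mapsto\int_0^te^{i(t-t')\Delta}\Theta r^{1/2}G\,dt'$$
is bounded from $L^2_{t,x}$ to $L^a_tL^b_x$. Duhamel's formula finishes the proof. ∎

Let $\Omega_k$ be the family of intervals $[(n-1)4^{-k},(n+1)4^{-k}]$, $n\in\mathbb Z$. For $z\in C(I;L^2)$ define
$$Y(z)=\sup\sum_n\|S(t_{n+1})^{-1}z(t_{n+1})-S(t_n)^{-1}z(t_n)\|_2^2,$$
$$X^*_k(z)=\sum_{\omega\in\Omega_k}\sup_{\omega\cap I}\big(2^{-k}\|\tilde P_kz\|_\infty\big)^p .$$
The first supremum is over partitions of $I$.

**Lemma 2.2.** *Let $\kappa=\sup_I\|z\|_2$ and let $(a,b)$ be as in Lemma 2.1. Then*
$$\|z\|^a_{L^a_tL^b_x}\lesssim\kappa^{a-2}(\kappa^2+Y(z)),\qquad X_k^*(z)\lesssim\kappa^{p-2}(\kappa^2+Y(z)).$$

*Proof.* For $z=Sz_0$, the second bound follows from Lemma 2.1, Bernstein's inequality and the Sobolev inequality in time on each $\omega$. Here we use $\|\tilde P_k\partial_tz\|_b\lesssim4^k\|z\|_b$.

In general, stop each time $S^{-1}z$ has moved by $2^{-n}\kappa$. This writes $S^{-1}z$ as a sum over $n\ge0$ of step functions of size $O(2^{-n}\kappa)$ with $O(1+4^nY/\kappa^2)$ steps. Apply the bound for free waves to each step. The series in $n$ converges because $a,p>2$. ∎

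### 2.2. Bilinear estimates

Say that $z$ is *at frequency $k$* if it is Lipschitz in $t$ with values in $L^2$ and has Fourier support in that of $\tilde P_k$. For such $z$ put
$$dM(z)=\Big(\int|\mathcal Lz|\,\overline{|z|}\,dx\Big)dt .$$
Here $\overline{|z|}\ge|z|$ is the fixed average which arises in the next proof.

**Lemma 2.3.** *There is a constant $k_0$ such that, if $f,z$ are at frequencies $j,k$ with $j\le k-k_0$, then for every $y$*
$$2^{k-j}\|f(\cdot-y)z\|^2_{L^2(I\times\mathbb R^2)}\lesssim\sum_{t\in\partial I}\|f\|_2^2\|z\|_2^2+\int_I\|f\|_2^2\big(\|z\|_2^2dt+dM(z)\big)+\int_I\|z\|_2^2\,dM(f).$$
*Suppose instead that $|f|^2\le r_l(x_l)$ for $l=1,2$, where $\|r_l\|_{L^1}\le\rho$ and $r_l+|r_l''|\lesssim\min(r_l,\rho)$. Then the same bound holds with $j=0$, with $\rho$ in place of $\|f\|_2^2$, and without the last term.*

*Proof.* Split $z$ into two pieces with $|\xi_l|\gtrsim2^k$, $l=1,2$. By (2.1) it suffices to treat one piece, say $l=1$. We will not use $\mathcal A_1=0$.

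Let $r(t,x_1)=\int|f|^2dx_2$ and $m=\int_{-\infty}^{x_1}r$, and put
$$\Xi=\sup_{y_1}\int_I\int r(t,x_1-y_1)|z|^2dxdt<\infty .$$
Bernstein's inequality gives $|f|^2\lesssim2^jr$. So we must bound $2^k\Xi$ by the right side of the lemma, which we call $\mathrm{RHS}$.

The density $\mathbf p=\operatorname{Im}\langle\mathbb D_1z,z\rangle$ satisfies
$$\partial_t\mathbf p=\tfrac12\partial_1\Delta|z|^2-2\partial_l\operatorname{Re}\langle\mathbb D_lz,\mathbb D_1z\rangle+\operatorname{Im}\big(\langle\mathbb D_1\mathcal Lz,z\rangle+\langle\mathbb D_1z,\mathcal Lz\rangle\big)+O\big(|z||\mathbb Dz|+|z|^2\big).$$
Also $\partial_t|f|^2+2\partial_l\operatorname{Im}\langle\mathbb D_lf,f\rangle=2\operatorname{Re}\langle\mathcal Lf,f\rangle$.

Differentiate $\int m\,\mathbf p\,dx$ in time, and move $\mathbb D_1$ off $\mathcal Lz$ by an integration by parts. The main term is $2\int r|\mathbb D_1z|^2$. The flux of $|f|^2$ and the term containing $r''$ contribute $O((2^{j+k}+4^j)\Xi)$. All other terms contribute $O(2^k\,\mathrm{RHS})$. This holds for every translate of $f$.

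Now $2^kz$ is the convolution of $\partial_1z$ with an integrable kernel. Hence
$$4^k\Xi\lesssim2^k\,\mathrm{RHS}+2^{j+k}\Xi,$$
and the last term is absorbed. For the second statement take $r=r_1$, which does not depend on $t$. ∎

## 3. Heat flows issued from weak solutions

Let $P_{\rm hi}$ be the Fourier cutoff to $|\xi|\ge\epsilon^4$, and let $P_{\rm lo}=1-P_{\rm hi}$. In Sections 3–6, $u$ is a weak solution on $[0,T]$ such that
$$T\le\epsilon^4,\qquad E(u(t))\le E,\qquad\|P_{\rm hi}\nabla u(t)\|_2\le\epsilon^2\quad\text{for all }t. \tag{H}$$

### 3.1. Estimates at a fixed time

Let $f$ be a map with $E(f)\lesssim1$ and $\|P_{\rm hi}\nabla f\|_2\lesssim\epsilon^2$. Suppose first that $\nabla f\in H^\infty$.

While the heat flow $v$ from $f$ is smooth and $s\le2$, the energy identity gives $\|v(s)-f\|_2\lesssim1$. Hence $\|P_{\rm lo}\nabla(v-f)\|_2\lesssim\epsilon^4$. The energy identity then gives
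$$\|P_{\rm hi}\nabla v(s)\|_2^2+\int_0^s\|\tau\|_2^2\lesssim\epsilon^4 .$$
So every unit disc carries energy $O(\epsilon^4)$. By the small energy regularity theorem [26], the flow is smooth up to $s=2$, and
$$\int_0^2\|\tau\|_2^2ds\lesssim\epsilon^4,\qquad\|v(s)-f\|_2\lesssim\epsilon^2\sqrt s,\qquad|\nabla^nv|\lesssim_n\epsilon^2s^{-n/2}\quad(n\ge1). \tag{3.1}$$

Define the majorants
$$\Psi_0^2=K_0*|\nabla v(\tfrac12)|^2,\qquad\Psi_k^2=4^{-k}K_k*|\tau(\tfrac12s_k)|^2\quad(k\ge1),$$
$$h_k=\sum_{j\le k}\Psi_j,\qquad V_k=\sum_{j\le k}2^{k-j}\Psi_j^2 .$$
The function $\Psi_k$ varies by a bounded factor on discs of radius $2^{-k}$, so it obeys Bernstein's inequalities.

Solutions of $\partial_sX=\mathcal JX$ satisfy Kato's inequality $\partial_s|X|\le\Delta|X|+C|\nabla v|^2|X|$. Together with interior parabolic estimates this gives $|D^n\psi_l(1)|\lesssim\Psi_0$ and, at level $k$,
$$|D^n\tau|\lesssim2^{(n+1)k}\Psi_k,\qquad|\nabla v|\lesssim h_k. \tag{3.2}$$
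The last bound follows by integrating $\partial_s\psi_l=D_l\tau$ from $s=1$. By Kato's inequality and (3.1),
$$\sum_{k\ge1}\|\Psi_k\|_2^2\lesssim\epsilon^2,\qquad\|\Psi_0\|_2\lesssim1,\qquad\|\Psi_0\|_4+\|\Psi_0\|_\infty\lesssim\epsilon .$$

Next put
$$a_k=\epsilon2^{-\gamma k}+\sum_{1\le j\le k}2^{-\gamma(k-j)}2^{-j/2}\|\Psi_j\|_4,\qquad F_k=\sum_{j\ge k}a_j^4 .$$
Then, for $j\le k$,
$$\begin{gathered}\|h_k\|_4\lesssim2^{k/2}a_k,\qquad\|h_k\|_\infty\lesssim2^ka_k,\qquad\sum_ka_k^2\lesssim\epsilon^2,\\ a_j\le2^{\gamma(k-j)}a_k,\qquad F_j\lesssim2^{4\gamma(k-j)}F_k .\end{gathered} \tag{3.3}$$
In particular
$$\int_0^1\big(\|\nabla v\|_\infty^2+\|\nabla v\|_4^4+\|\tau\|_2\|\nabla v\|_\infty\big)ds\lesssim\epsilon^2. \tag{3.4}$$
For two such flows, the normal part of $v-v'$ is $O(|v-v'|^2)$. Hence the $L^2$ energy estimate and (3.4) give
$$\|v(s)-v'(s)\|_2\lesssim\|f-f'\|_2\qquad(s\le1). \tag{3.5}$$

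For general $f$ let $f^m=\pi(P_{\le m}f)$, where $\pi$ is a smooth extension of the nearest point projection onto $\mathcal N$. We have
$$\|f-P_{\le m}f\|_2\lesssim\epsilon^22^{-m},\qquad\|\nabla P_{\le m}f\|_\infty\lesssim\epsilon^22^m .$$
So $P_{\le m}f$ is uniformly close to $\mathcal N$, $\|\nabla(f^m-f)\|_2\lesssim\epsilon^2$, and $f^m-f\to0$ in $H^1$. By (3.5) the flows from $f^m$ converge to a flow $v$ which satisfies all the bounds above. Lower semicontinuity of the energy gives $\nabla v(s)\to\nabla f$ in $L^2$ as $s\to0$.

### 3.2. The Schrödinger tension field

From now on $v(s,t,x)$ is the heat flow from $u(t)$.

**Lemma 3.1.** *For $s>0$ and all $n$ we have $\partial_tv(s)\in L^\infty_tH^n$. For almost every $t$,*
$$|Z(s)|\lesssim\int_0^se^{(s-s')\Delta}|\mathcal C(s')|\,ds'. \tag{3.6}$$

*Proof.* Let $u^m=\pi(P_{\le m}u)$, with heat flow $v^m$ and tension field $Z^m$. Let $\Pi(y)$ be the projection onto $T_y\mathcal N$. By (1.2),
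$$Z^m(0)=\Pi(u^m)\big(\partial_lG^m_l+H^m\big),\qquad G_l^m=d\pi(P_{\le m}u)P_{\le m}(J(u)\partial_lu)-J(u^m)\partial_lu^m,$$
$$H^m=-\partial_l\big[d\pi(P_{\le m}u)\big]P_{\le m}(J(u)\partial_lu)-d\pi(P_{\le m}u)P_{\le m}\big((\partial_lJ(u))\partial_lu\big).$$
For each $t$, $G^m\to0$ in $L^2$. Also $H^m$ converges in $L^1$ to $-(\partial_l\Pi(u))J(u)\partial_lu$, which is normal at $u$. So $\Pi(u^m)H^m\to0$ in $L^1$. These norms are bounded uniformly in $t$.

Write $Z^m=Z^m_{\rm hom}+Z^m_{\rm inh}$, where the first part carries the datum $Z^m(0)$ and the second carries the source in (1.5). Fix $s$ and $\chi\in C_c^\infty$. Solve $\partial_{s'}X=-\mathcal JX$ backward from $X(s)=\Pi(v^m)\chi$.

By (3.4), $\|X\|_\infty\lesssim_\chi1$. In the energy estimate for $\|DX\|_2^2$ the errors are $\int|\tau||\nabla v||X||DX|$ and $\int|\nabla v|^2|X||D_lD_lX|$. So (3.4) also gives $\|DX(0)\|_2\lesssim_\chi1$, uniformly in $m$. Therefore
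$$\int Z^m_{\rm hom}(s)\cdot\chi=\int Z^m(0)\cdot X(0)\to0,$$
boundedly in $t$.

The part $Z^m_{\rm inh}(s)$ is bounded in every $L^\infty_tH^n$. By Kato's inequality and (3.4),
$$\|Z^m_{\rm inh}(s)\|_1\lesssim\big(E(u^m)-E(v^m(s))\big)^{1/2}.$$
In the limit, $Z(s)\in L_t^\infty H^n$ and $\|Z(s)\|_1\lesssim(E(u)-E(v(s)))^{1/2}$. This tends to $0$ with $s$. Now (1.5) holds for $s>0$, and Kato's inequality gives (3.6). ∎

At level $j$ we have $|\mathcal C|\lesssim2^j\Psi_jh_j^2$, and
$$\sum_{j\ge k}2^{-j}\|\Psi_jh_j^2\|_1\lesssim\sum_{j\ge k}\|\Psi_j\|_2\,a_j^2\lesssim F_k^{1/2}.$$
So (3.6) and interior estimates give, at level $k$ and for $1\le b\le\infty$,
$$\|D^nZ\|_b\lesssim2^{nk}4^{k(1-1/b)}F_k^{1/2}. \tag{3.7}$$

### 3.3. The gauge

At $s=1$ we transport a unitary frame from the origin along the $t$-axis, then in the $x_2$ direction, then in the $x_1$ direction. We extend it by parallel transport in $s$. Put $\mathcal A=A(1)$ and $b=A_x-\mathcal A_x$.

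By (1.4), $\mathcal A_1=0$, and $\mathcal A_2,\mathcal A_t$ are line integrals of the curvature. At $s=\frac12$ we have $\|\nabla v\|_2\|\nabla^2v\|_2\lesssim\epsilon^2$ and $\|\partial_tv\|_{H^n}\lesssim\epsilon$. Use the Sobolev inequality in one variable, and integrate $\partial_tv$ over $[0,T]$. This gives
$$\int\sup_{t,x_2}\Psi_0^2\,dx_1+\int\sup_{t,x_1}\Psi_0^2\,dx_2\lesssim\epsilon^2,\qquad|\partial_x^n\mathcal A|\lesssim\epsilon^2,\qquad\int\sup_t\int\Psi_0^2\,dx_1dx_2\lesssim1 .$$
The function $\Psi_0$ is slowly varying, so these suprema may be mollified. Hence Section 2 applies to $\mathcal A$, and the second part of Lemma 2.3 applies to $f=\Psi_0$ with $\rho\approx\epsilon^2$.

Now integrate (1.4) in $s$. We find that (3.2) and (3.7) also hold for ordinary derivatives in the frame. Moreover, at level $k$,
$$|\partial_x^n\psi_x|\lesssim2^{nk}h_k,\qquad|\partial_x^nb|\lesssim\sum_{j\le k}2^{(n-1)j}\Psi_jh_j\lesssim2^{(n-1)k}V_k, \tag{3.8}$$
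$$|A_t-\mathcal A_t|\lesssim\sum_{1\le j\le k}\big(\Psi_j^2+2^{-j}\Psi_jZ_j\big). \tag{3.9}$$
Here $Z_j$ is the mean of $|Z(s)|$ over level $j$. Since $\gamma<\frac12$, (3.3) and (3.7) give
$$2^{-k}\|A_x\|_\infty+4^{-k}\|A_t\|_\infty+8^{-k}\|\partial_tA_x\|_\infty\lesssim a_k^2+F_k\lesssim F_k^{1/2}. \tag{3.10}$$
Each further $x$-derivative costs a factor $2^k$.

## 4. Evolution along the heat direction

Put
$$H_k=\sum_j\min\big(1,2^{-\frac{15}{16}(j-k)}\big)\Psi_j,\qquad g_k=\sum_{j\ge k}2^{-(j-k)/32}\Psi_j .$$
Note that $\|g_k\|_2\lesssim1$.

**Proposition 4.1.** *There is an absolute constant $C_0\ge1$, independent of $p$ and $\gamma$, with the following property. For all integers $k,L\ge1$ we can write $Z(s_k)=\partial_tU+Z'+Z''$, where*
$$2^k|\tilde P_kZ'|+8^kK_k*|U|\lesssim K_k*(g_kH_k^2), \tag{4.1}$$
$$2^kK_k*|U|\lesssim\epsilon^2\sum_{j>k}2^{-\frac{15}{16}(j-k)}\bar\Psi_j, \tag{4.2}$$
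$$\|Z''\|_1\lesssim2^{C_0L}F_k+2^{-L/4}F_k^{1/2}. \tag{4.3}$$
*The implicit constants do not depend on $k$ or $L$.*

*Proof.* Write $F=F_k$. For $s$ at level $j>k$ put $s^+=\min(4^Ls,s_k)$, which lies at level $j^+=\max(j-L,k)$. Let
$$W=-\int_s^{s^+}\tau\,ds',\qquad w_j=\sum_{j^+\le m\le j}a_m .$$
By (3.2) and (3.3),
$$|W|\lesssim\sum_{j^+\le m\le j}2^{-m}\Psi_m,\qquad\|W\|_\infty\lesssim w_j,\qquad\|\partial_x^nW\|_\infty\lesssim2^{nj}a_j\quad(n\ge1).$$
By (1.4), for $\alpha=t,1,2$,
$$\partial_\alpha W=\psi_\alpha(s)-\psi_\alpha(s^+)+\int_s^{s^+}A_\alpha\tau\,ds'. \tag{4.4}$$

**Step 1. Negligible terms.** Call a function *negligible* if, for almost every $t$,
$$\int_0^{s_k}\|\cdot\|_1\,ds\lesssim2^{CL}F+2^{-L/3}F^{1/2}.$$
In this proof the $C$ in $2^{CL}$ is absolute.

At level $j$, call *basic* the fields $W$, $2^{-j}\psi_x$, $4^{-j}\tau$, evaluated at heat times in $[s,s^+]$, and their derivatives $(2^{-j}\partial_x)^n$. A basic field has $L^4$ norm $O(2^{CL}2^{-j/2}a_j)$ and $L^\infty$ norm $O(2^{CL}a_j)$. Those which come from $W$ or $\tau$ also have $L^2$ norm $O(2^{CL}2^{-j}\sum_{j^+\le m\le j}\|\Psi_m\|_2)$.

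Call a term *cubic* if it is $16^j$ times a product of one of two kinds:

- three basic fields, one of which comes from $W$ or $\tau$;
- two basic fields and $4^{-j}(2^{-j}\partial_x)^nZ$.

By Hölder's inequality, (3.3) and (3.7), a cubic term has $L^1_sL^1_x$ norm $O(2^{CL}F^{1/2})$. This yields two rules.

(a) A cubic term times a factor which is $O(2^{CL}F^{1/2})$ in $L^\infty$ is negligible. Such factors include the normalized connection coefficients in (3.10), the field $4^{-j}Z$, and any product of two basic fields.

(b) $16^j$ times a product of four basic fields is negligible.

A derivative of the coefficients of $\mathcal G$ produces a factor $\psi_\alpha$ or $A_\alpha$, and $\psi_t=i\tau+Z$. So in all the identities below, terms in which $\mathcal G$ is differentiated are negligible. We write $\equiv$ for equality modulo negligible terms.

**Step 2. The normal form.** By (4.4),
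$$\mathcal C\equiv\mathcal G(\partial_lW,\partial_lW,\tau)+\mathcal C_1,\qquad|\mathcal C_1|\lesssim2^j\Psi_jh_{j^+}h_j .$$
For $j>k+L$ we have $4^{-j}\|\mathcal C_1\|_1\lesssim2^{-L/2}\|\Psi_j\|_2\,a_{j-L}a_j$. So this part of $\mathcal C_1$ is negligible. Let $\mathcal C_2$ be the part with $j\le k+L$. There $j^+=k$.

Let $\mathcal L_0=\partial_t-i\Delta$. The Leibniz rule and the antilinearity of $\mathcal G$ in its last slot give
$$\begin{aligned}2i\,\mathcal G(\partial_lW,\partial_lW,\tau)\equiv{}&-(\partial_t+i\Delta)[\mathcal G(W,W,\tau)]+4i\,\partial_l[\mathcal G(\partial_lW,W,\tau)]\\&+2\mathcal G(\mathcal L_0W,W,\tau)+\mathcal G(W,W,\mathcal L_0\tau).\end{aligned}$$
By (4.4), (1.5) and (1.6), we may replace $\mathcal L_0W$ by $Z(s)-Z(s^+)$ and $\mathcal L_0\tau$ by $\Delta Z$ here.

The term containing $Z(s^+)$ satisfies
$$4^{-j}\|Z(s^+)\|_2\|W\|_4\|\tau\|_4\lesssim2^{(j^+-j)/2}F^{1/2}w_ja_j .$$
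The sum over $j>k+L$ is $O(L2^{-L/2}F^{1/2})$, and the sum over $j\le k+L$ is $O(L^2F)$. So this term is negligible. Finally,
$$\begin{aligned}\mathcal G(W,W,\Delta Z)\equiv{}&\Delta[\mathcal G(W,W,Z)]-4\partial_l[\mathcal G(\partial_lW,W,Z)]\\&+2\mathcal G(\Delta W,W,Z)+2\mathcal G(\partial_lW,\partial_lW,Z).\end{aligned}$$

Collect the terms with an undifferentiated $Z$, together with $R(Z,\psi_l)\psi_l$, into a real linear potential $\mathcal P$. Put $\mathcal H=\partial_s-D_lD_l-\mathcal P$. Then (1.5) becomes
$$\mathcal HZ\equiv\partial_t\mathcal T_0+\Delta\mathcal T_1+\partial_l\mathcal T_{2,l}+\mathcal C_2. \tag{4.5}$$
Here $\mathcal T_0$ is a multiple of $\mathcal G(W,W,\tau)$. The term $\mathcal T_1$ is a combination of $\mathcal G(W,W,\tau)$ and $\mathcal G(W,W,Z)$. The term $\mathcal T_{2,l}$ is a combination of $\mathcal G(\partial_lW,W,\tau)$ and $\mathcal G(\partial_lW,W,Z)$. At level $j$,
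$$\|\mathcal P\|_\infty\lesssim4^ja_jw_j,\qquad4^{-j}\|\mathcal P\|_\infty+16^{-j}\|\partial_t\mathcal P\|_\infty\lesssim2^{CL}F^{1/2}. \tag{4.6}$$
For the time derivative we used that $\partial_t$ of a basic field is $O(2^{CL}4^j(a_j+F^{1/2}))$ in $L^\infty$.

**Step 3. Solving (4.5).** The first bound in (4.6) is linear in $w_j$. Hence, by (3.3),
$$\int_{s_j}^{s_k}\|\mathcal P\|_\infty ds\lesssim\epsilon^2\min(L,j-k).$$
By Kato's inequality, the propagator of $\mathcal H$ from level $j$ up to time $s\le s_k$ is bounded pointwise by the heat kernel times $2^{\min(L,j-k)/64}$.

Define $U_0,U_1,U_2$, with zero data, by
$$\mathcal HU_0=\mathcal T_0,\qquad(\partial_s-\Delta)U_1=\Delta\mathcal T_1+\partial_l\mathcal T_{2,l},\qquad\mathcal HU_2=\mathcal C_2 .$$
We start at $s=s_m$ and let $m\to\infty$. This is legitimate because $\|Z(s_m)\|_1\lesssim F_m^{1/2}\to0$ and all bounds are uniform in $m$.

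The terms $4^j\mathcal T_0$, $4^j\mathcal T_1$ and $2^j\mathcal T_2$ are cubic, and so are their normalized derivatives. By Duhamel's formula, a source at level $m\ge j$ therefore contributes at level $j$ with a factor at most $2^{j-m}$. For $m$ close to $j$ we put the derivatives on the source, and we use interior estimates for $\nabla U_0$. This gives
$$\sum_{j>k}\ \sup_{\text{level }j}\Big(4^j\|U_0\|_1+2^j\|\nabla U_0\|_1+\|U_1\|_1+2^{-j}\|\nabla U_1\|_1\Big)\lesssim2^{CL}F^{1/2}. \tag{4.7}$$

Let $Z^\sharp=Z-\partial_tU_0-U_1-U_2$. By (4.5),
$$\mathcal HZ^\sharp\equiv-\big[\partial_t,\,D_lD_l+\mathcal P\big]U_0+(D_lD_l-\Delta+\mathcal P)U_1 .$$
The right side is negligible by (3.10), (4.6) and (4.7). So $Z^\sharp(s_k)$ satisfies (4.3).

The part of $U_1(s_k)$ coming from the sources which contain $Z$ has $L^1$ norm
$$\lesssim2^{CL}\sum_{j>k}2^{k-j}a_j^2F^{1/2}\lesssim2^{CL}F .$$
We add it to $Z^\sharp(s_k)$ and call the sum $Z''$. Let $Z'$ be the rest of $U_1(s_k)+U_2(s_k)$, and let $U=U_0(s_k)$.

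We have $|W|\lesssim2^{-k}H_k$, $h_k\le H_k$, and $|\partial_xW|\lesssim h_j\lesssim2^{\frac{15}{16}(j-k)}H_k$. So the contribution of level $j$ to the left side of (4.1) is at most
$$C\,2^{(j-k)/64}\,2^{k-j}K_k*\big(\Psi_j(H_k^2+h_jH_k)\big)\lesssim2^{-(j-k)/32}K_k*(\Psi_jH_k^2).$$
This proves (4.1). For (4.2), use instead $\|W\|_\infty^2\lesssim\epsilon^2(j-k+1)$. ∎

## 5. Evolution along the Schrödinger direction

### 5.1. The renormalized fields

Put $\theta=\frac12+\frac1{16C_0}$. Choose $q\in(1,\frac43)$ so close to $1$ that $q/\theta\le2$ and the exponent $r$ conjugate to $q/\theta$ satisfies $r\ge2q$. Put $p=2q$, and choose $\gamma\in(\frac1{2q},\frac12)$.

Extend $F_k(t)$ by zero outside $[0,T]$. For each $\omega\in\Omega_k$ whose interior meets $[0,T]$, let $m_\omega>0$ be the mean of $F_k$ over $\omega$. Let $L_\omega\ge1$ be the least integer with $2^{4C_0L_\omega}\ge1/m_\omega$. Let $U^\omega$ be given by Proposition 4.1 with $L=L_\omega$. Take a partition of unity $\chi_\omega(t)$ subordinate to $\Omega_k$, with $|\chi'_\omega|\lesssim4^k$. For $k\ge1$ define
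$$\varphi_k=2^{-k}P_k\tau(s_k)-\sum_\omega\chi_\omega\,2^{-k}\Delta P_kU^\omega,\qquad\Phi_k=|\varphi_k|,\qquad e_k=\|\Phi_k\|_2 .$$
Put $\Phi_0=\Psi_0$.

**Lemma 5.1.** *We have $\mathcal L\varphi_k=\mathbf N_k'+\mathbf N_k''$, where*
$$|\mathbf N_k'|\lesssim K_k*\big(V_k\Psi_k+g_kH_k^2+\Psi_k\big),\qquad\|\mathbf N_k''\|_1\lesssim2^k\sum_{\omega\ni t}m_\omega^{\theta-1}(F_k+m_\omega). \tag{5.1}$$
*Moreover $\sum_{k\ge1}e_k^2\lesssim\epsilon^2$, and*
$$\Psi_k\lesssim\eta_k:=\Big(\sum_{j\ge0}2^{-\frac74|k-j|}\bar\Phi_j^2\Big)^{1/2}. \tag{5.2}$$

*Proof.* Apply $2^{-k}P_k$ to (1.6) at $s=s_k$, and replace $\partial_sZ$ using (1.5). We go through the resulting terms.

By (3.8), the terms containing $b$ and the terms cubic in $\psi,\tau$ are $O(K_k*(V_k\Psi_k))$. The commutator (2.1) and the term $\mathcal A_t\tau$ are $O(K_k*\Psi_k)$.

By (3.9), $|A_t-\mathcal A_t|\lesssim V_k+\sum_{j\le k}2^{j-k}4^{-j}Z_j^2$. The second part goes into $\mathbf N_k''$, since
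$$\sum_{j\le k}2^{j-k}4^{-j}\|Z_j\|_4^2\|\Psi_k\|_2\lesssim2^k\sum_{j\le k}4^{j-k}F_j\lesssim2^kF_k .$$
The terms $(D_lD_l-\Delta)Z$ and $R(Z,\psi_l)\psi_l$ also contribute $O(2^kF_k)$ in $L^1$.

There remains $2^{-k}\Delta P_kZ(s_k)$. We multiply it by $\sum\chi_\omega=1$ and insert Proposition 4.1. The terms $\partial_tU^\omega$ cancel. The terms $Z'$, $\chi_\omega'U^\omega$ and $\mathbb D_l\mathbb D_l\Delta P_kU^\omega$ are covered by (4.1). The choice of $L_\omega$ turns (4.3) into the second bound of (5.1).

The bound on $\sum e_k^2$ follows from (4.2).

For (5.2), let $\mathbf n=(\partial_s-\Delta)\tau$. At level $j$ we have $|\mathbf n|\lesssim\epsilon^28^j\Psi_j$. For $s=\frac12s_k$ write
$$\tau(s)=\sum_{j\ge0}\Big(e^{(s-s_j)\Delta}P_j\tau(s_j)+\int_{s_j}^se^{(s-s')\Delta}P_j\mathbf n(s')\,ds'\Big).$$
In the integrals we sum over $j$ first. For $s'>s$ the projections add up to a cutoff to $|\xi|\lesssim s'^{-1/2}$, on which the backward heat flow has an integrable kernel. For $s'<s$ they add up to a cutoff to $|\xi|\gtrsim s'^{-1/2}$, on which the heat flow gains any power of $s'/s$. Together with (4.2), this gives
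$$\Psi_k\lesssim\sum_{j\ge0}2^{-\frac{15}{16}|k-j|}\big(\bar\Phi_j+\epsilon^2\bar\Psi_j\big).$$
Square this inequality and iterate it. The remainders tend to $0$ in $L^1_x$, and (5.2) follows. ∎

### 5.2. Control of the nonlinearities

Put
$$\Lambda_k^2=\sum_{j\le k}2^{k-j}\bar\Phi_j^2,\qquad\zeta_k=\sum_{j\le k}2^{-(k-j)/12}\bar\Phi_j+\sum_{j>k}2^{-\frac78(j-k)}\bar\Phi_j .$$
By (5.2), $V_k\lesssim\Lambda_k^2+\eta_k^2$ and $H_k\lesssim\sum_{j\le k}\bar\Phi_j+\zeta_k$. For $j\le k$ we have $\bar\Phi_j\le2^{-(k-j)/16}\Lambda_k^{1/4}\zeta_k^{3/4}$. Hence
$$|\mathbf N_k'|\lesssim K_k*\Big(\Lambda_k^2\eta_k+(g_k+\eta_k)\big(\Lambda_k^{1/2}\zeta_k^{3/2}+\zeta_k^2\big)+\Psi_k\Big).$$

Let $I\subset[0,T]$ be an interval, and take all space-time norms over $I\times\mathbb R^2$. The quantity
$$\mathcal W_k=\|\Lambda_k\eta_k\|^2_{L^2}+\|\zeta_k\|^{8/3}_{L^{8/3}_tL^8_x}$$
is additive in $I$. We put $g_k+\eta_k$ in $L^\infty_tL^2_x$. Then, for $z\ge0$, Hölder's inequality gives
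$$\begin{aligned}\int_I\!\int|\mathbf N_k'|z\lesssim{}&\mathcal W_k^{1/2}\|\Lambda_k\bar z\|_{L^2}+\mathcal W_k^{9/16}\|\Lambda_k\bar z\|_{L^2}^{1/2}\|z\|^{1/2}_{L^{8/3}_tL^8_x}\\&+\mathcal W_k^{3/4}\|z\|_{L^4}+\int_I\|\Psi_k\|_2\|z\|_2\,dt .\end{aligned} \tag{5.3}$$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator in time. Define the measures
$$d\mathcal Y_k=4^k(\mathcal MF_k)^q\,dt,\qquad d\mu_k=\epsilon^2dt+\sum_{1\le j\le k}d\mathcal Y_j .$$
Since $F_k$ decreases in $k$,
$$\mathcal Y_j\le4^{j-k}\mathcal Y_k,\qquad\mu_j\lesssim4^{j-k}\mu_k\qquad(j\ge k). \tag{5.4}$$

The numbers $y_\omega=4^k\int_{\omega\cap I}m_\omega^{\theta-1}(F_k+m_\omega)dt$ are $O(m_\omega^\theta)$. Therefore
$$y_\omega^{q/\theta}\lesssim4^k\int_{\omega\cap I}m_\omega^{q-1}(F_k+m_\omega)\,dt\lesssim\mathcal Y_k(\omega\cap I).$$
Hölder's inequality in $\omega$ gives
$$\int_I\!\int|\mathbf N_k''|z\lesssim\mathcal Y_k(I)^{\theta/q}\Big(\sum_\omega\sup_{\omega\cap I}(2^{-k}\|z\|_\infty)^r\Big)^{1/r}. \tag{5.5}$$

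We now measure $\varphi_k$ on $I$ by
$$X_k=\|\Phi_k\|^{8/3}_{L^{8/3}_tL^8_x},\qquad B_k=\sum_{j\le k}2^{k-j}\sup_y\|\Phi_j(\cdot-y)\Phi_k\|^2_{L^2},$$
and by $X_k^*=X^*_k(\varphi_k)$, $Y_k=Y(\varphi_k)$, $M_k=M(\varphi_k)(I)$. For $k\ge1$ all of these are $O(4^k)$. We also have $X_0+B_0\lesssim\epsilon^2|I|$, and $\|\Phi_k\|_{L^4}^4\lesssim\epsilon^{4/3}X_k$ for $k\ge1$.

Expanding $\Lambda_k^2\eta_k^2$ and $\zeta_k$, and grouping the products by their larger index, we obtain
$$\mathcal W_k\lesssim\nu_k:=\sum_{j\le k}2^{-(k-j)/12}(X_j+B_j)+\sum_{j>k}2^{-\frac94(j-k)}(X_j+B_j). \tag{5.6}$$
Indeed, a term $B_j$ with $j>k$ carries the weight $2^{-\frac{11}4(j-k)}$, and a term $X_j$ carries any power of $2^{k-j}$ below $\frac73$.

### 5.3. Frequency envelope bounds

**Proposition 5.2.** *Let $k\ge1$, let $\mu_k(I)\le\epsilon^2$, and let $t_*\in I$. Let $w_j=2^{-\frac{17}8(j-k)}$ for $j\ge k$. For $j<k$ let either $w_j=1$ (flat weights) or $w_j=2^{-(k-j)/24}$ (peaked weights). Then*
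$$\sum_{j\ge1}w_j\Big(\sup_Ie_j^2+Y_j+M_j+X_j+X_j^*\Big)\lesssim\mathcal E:=\sum_{j\ge1}w_je_j(t_*)^2+\mu_k(I).$$

*Proof.* We first argue under the additional assumption
$$\sum_{1\le j\le k}(M_j+X_j)\le\epsilon. \tag{5.7}$$
Let $\mathbf X,\mathbf Y,\mathbf M$ be the weighted sums over $j\ge1$ of $X_j+X_j^*+B_j$, of $Y_j$, and of $M_j$. They are finite because $\frac{17}8>2$.

By (5.6), $\sum w_j\nu_j\lesssim\mathbf X+\mathcal E$. By (5.4), $\sum w_j\mathcal Y_j(I)\lesssim\mathcal E$. Also $\sum_j\int_I(\|\Psi_j\|_2^2+e_j^2)dt\lesssim\epsilon^2|I|\le\mathcal E$. Finally, the weights decay geometrically beyond $k$, so
$$\sum_jw_j\sum_{k<m\le j}(M_m+X_m)\lesssim\mathbf M+\mathbf X. \tag{5.8}$$

**Step 1. Mass.** Take $z=\bar\Phi_j$ in (5.3) and (5.5). Young's inequality and $r\ge p$ give
$$M_j\lesssim\nu_j+X_j^*+\mathcal Y_j(I)+\int_I\|\Psi_j\|_2e_j\,dt .$$
Hence $\mathbf M\lesssim\mathbf X+\mathcal E$.

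**Step 2. Variation.** Let $I'$ be an interval of a partition of $I$, and let $\delta(I')$ be the norm of the increment of $S^{-1}\varphi_j$ over $I'$. Always $\delta(I')\lesssim\epsilon$. We estimate $\delta(I')$ by pairing $\varphi_j$ with $z=\tilde P_jS(t)z_0$, where $\|z_0\|_2=1$. By (2.1), $\|\mathcal Lz\|_2\lesssim1$.

Call $I'$ *good* if $\sum_{k<m\le j}(M_m+X_m)(I')\le1$. Apply Lemma 2.3 to the pairs $(\Phi_m,z)$ with $m\le j-k_0$, and sum in $m$ using $\sum_me_m(t)^2\lesssim\epsilon^2$. For the remaining $m$ use the $L^4$ norms. On a good interval this gives, by (5.7),
$$\|\Lambda_j\overline{|z|}\|_{L^2(I'\times\mathbb R^2)}\lesssim1 .$$
Now apply (5.3), (5.5) and Lemmas 2.1–2.2. The exponents $\frac12,\frac9{16},\frac34,\frac\theta q$ are all at least $\frac12$, and $\delta(I')\lesssim1$. So on a good interval
$$\delta(I')^2\lesssim\mathcal W_j(I')+\mathcal Y_j(I')+\int_{I'}(\|\Psi_j\|_2^2+e_j^2)\,dt .$$
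The right side is additive in $I'$. The number of other intervals is at most $\sum_{k<m\le j}(M_m+X_m)(I)$, and each contributes $O(\epsilon^2)$. By (5.8) and Step 1, $\mathbf Y\lesssim\mathbf X+\mathcal E$.

**Step 3. Absorption.** We have $\sup_Ie_j^2\lesssim e_j(t_*)^2+Y_j$ and $\sup_Ie_j\lesssim\epsilon$. So Lemma 2.2 gives
$$X_j+X_j^*\lesssim\epsilon^{p-2}\big(e_j(t_*)^2+Y_j\big).$$
Lemma 2.3, summed over the lower frequency, gives
$$B_j\lesssim\epsilon^2\big(\sup_Ie_j^2+M_j\big)+\int_Ie_j^2\sum_{1\le m\le j}dM_m+\epsilon^{4/3}\sum_{|m-j|\le k_0}X_m+\epsilon^2|I|\,1_{j\le k_0}.$$
By (5.7), the integral is at most $\epsilon\sup_Ie_j^2+C\epsilon^2\sum_{k<m\le j}M_m$. Altogether
$$\mathbf X\lesssim\mathcal E+\epsilon^{p-2}(\mathbf X+\mathbf Y+\mathbf M).$$
With Steps 1 and 2, this proves the proposition under (5.7).

**Step 4. Removal of (5.7).** We use induction on $k$. The argument above applies to $k=0$, where (5.7) is empty, with $\mu_1$ in place of $\mu_0$. The bound with flat weights at $k-1$ gives $\sum_{1\le j\le k}(M_j+X_j)\lesssim\epsilon^2$. This implies (5.7) at $k$. ∎

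## 6. Summation over scales

**Proposition 6.1.** *Under* (H), *$\mu_n([0,T])\lesssim\epsilon^4$ for all $n$.*

*Proof.* Put $\beta_k=2^{-k}\|\Phi_k\|_\infty$, and define
$$\tilde X_k=4^k\int_0^Te_k^2\beta_k^p\,dt,\qquad\mathcal S_n=\sum_{k\ge1}\min(1,4^{n-k})\tilde X_k .$$
The sum $\mathcal S_n$ is finite, because $\sum_k4^{-k}\tilde X_k\lesssim\int\sum_ke_k^2\,dt$.

**Step 1. The forcing is bounded by $\mathcal S_n$.** By (5.2) and $\|\Phi_k\|_4^2\le2^ke_k\beta_k$,
$$a_j\lesssim\epsilon2^{-\gamma j}+\sum_{k\ge1}\min\big(2^{-\gamma(j-k)},2^{-(k-j)/4}\big)(e_k\beta_k)^{1/2}.$$
Since $\sum e_k^2\lesssim1$, Hölder's inequality gives $(\sum_{k\ge j}e_k^2\beta_k^2)^q\lesssim\sum_{k\ge j}e_k^2\beta_k^p$. Fix $\sigma>0$ with $2+\sigma<4\gamma q$. Then
$$F_j^q\lesssim2^{-(2+\sigma)j}+\sum_{k\ge1}\min\big(1,2^{-(2+\sigma)(j-k)}\big)e_k^2\beta_k^p .$$
Multiply by $4^j$, integrate in time, and sum over $j\le n$. The maximal theorem, which applies since $q>1$, gives
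$$\mu_n([0,T])\lesssim T+\mathcal S_n. \tag{6.1}$$

**Step 2. Stopping times.** Fix $k$. With the peaked weights centered at $k$, put
$$c_k(t)^2=4^{-k}\epsilon^2+\sum_jw_je_j(t)^2 .$$
This function is continuous and positive. Moreover $\sum_kc_k(t)^2\lesssim\epsilon^2$ for every $t$.

Starting from $0$, cut $[0,T]$ into finitely many consecutive intervals $I=[t_0,t_1]$ with
$$\mu_k(I)=\delta_0\,c_k(t_0)^2,$$
except that the last one may have smaller measure. Here $\delta_0$ is a small constant independent of $\epsilon$. Proposition 5.2 applies on each $I$. It gives $c_k(t')^2\lesssim c_k(t)^2+\mu_k(I)$ for all $t,t'\in I$. Hence $c_k\approx c_k(t_0)$ on $I$. It also gives $X_k^*\lesssim c_k(t_0)^2$. Therefore
$$4^k\int_Ie_k^2\beta_k^p\,dt\lesssim c_k(t_0)^4 .$$
The right side is $O(\int_Ic_k^2\,d\mu_k)$, except on the last interval, where it is $O(c_k(T)^4)$. Thus
$$\tilde X_k\lesssim c_k(T)^4+\int_0^Tc_k^2\,d\mu_k .$$

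**Step 3. Conclusion.** By (5.4), $\min(1,4^{n-k})\mu_k\lesssim\mu_n$. Summing in $k$ under the integral sign gives
$$\mathcal S_n\lesssim\epsilon^4+\epsilon^2\mu_n([0,T]).$$
Combine this with (6.1) and $T\le\epsilon^4$. ∎

For $z$ at a given frequency put $\|z\|_*^2=\sup_t\|z\|_2^2+Y(z)+M(z)$. Let $h=\sum_{j\ge0}\Psi_j$.

**Corollary 6.2.** *Under* (H) *the following hold on $[0,T]$.*

(i) $\sum_{k\ge1}\big(\|\varphi_k\|_*^2+\|\Psi_k\|^2_{L^\infty_tL^2_x}+\|\Psi_k\|^2_{L^4}\big)\lesssim\epsilon^2$.

(ii) $\|h\|_{L^4}\lesssim\epsilon$.

(iii) *If $z$ is at frequency $m$ with $|m-k|\le3$, then $\|V_k^{1/2}\overline{|z|}\|_{L^2}\lesssim\epsilon\|z\|_*$.*

(iv) *For $s$ at level $k$, $\|Z(s)\|_{L^{4/3}}+2^{-k}\|Z(s)\|_{L^{4/3}_tL^4_x}\lesssim\epsilon^2\sum_{j\ge k}2^{-j}\|\Psi_j\|_{L^4}$.*

(v) *$\nabla u\in L^4_{t,x}\cap C_tL^2_x$, and $E(u(t))$ is constant.*

*Proof.* For (i), apply Proposition 5.2 with flat weights on $[0,T]$ and let $k\to\infty$. Then use Lemma 2.2 and (5.2).

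By Lemmas 2.2 and 2.3, for $j\le k$ and $z$ at frequency $k$,
$$2^{k-j}\|\bar\Phi_j\overline{|z|}\|_{L^2}^2\lesssim\|\varphi_j\|_*^2\|z\|_*^2 .$$
For $j=0$ we read $\epsilon$ in place of $\|\varphi_j\|_*$. Summing in $j$ gives (iii). Taking $z=\varphi_k$ and using Schur's test gives $\|h^2\|_{L^2}\lesssim\epsilon^2$, which is (ii).

Part (iv) follows from (3.6), (ii) and Bernstein's inequality.

For (v), (3.2) and Fatou's lemma give $\nabla u\in L^4$. Next, $\frac d{dt}E(v(s_k,t))=-\int\tau\cdot Z$. By (iv), the $L^1_t$ norm of this derivative is $O(\|\Psi_k\|_{L^4})$, which tends to $0$. So $E(u(t))$ is constant. Weak continuity then implies strong continuity. ∎

## 7. Proof of Theorem 1.1 and Theorem 1.2

### 7.1. Difference estimates

Let $\|w\|_S=\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^4}$, on any interval $[0,T']\subset[0,T]$.

**Lemma 7.1.** *Assume* (H), *and let $D$ be the connection at heat time $s_K$. If $w$ is Lipschitz in $t$ with values in every $H^n$ and $(D_t-iD_lD_l)w=G$, then, uniformly in $K$,*
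$$\|w\|_S\lesssim\|w(0)\|_2+\|G\|_{L^{4/3}} .$$

*Proof.* By (3.8), $|\partial_xb|+|b|^2+|b|\lesssim h^2$. By (3.9) and Corollary 6.2, $A_t-\mathcal A_t$ is the sum of a term $O(h^2)$ and a term whose $L^{4/3}_tL^4_x$ norm is at most
$$C\sum_j\|\Psi_j\|_{L^\infty_tL^2_x}\|Z_j\|_{L^{4/3}_tL^4_x}\lesssim\epsilon^2 .$$
Hence
$$\mathcal Lw=2i\,\partial_l(b_lw)+G_1,\qquad\|G_1\|_{L^{4/3}+L^1_tL^2_x}\lesssim\|G\|_{L^{4/3}}+\epsilon^2\|w\|_S .$$

Let $w_k=P_kw$ and $\tilde w_k=\sum_{|m-k|\le3}w_m$. Write $b=\sum_{j\le K}b^j$, where $b^j$ is the integral of $-R(\tau,\psi_x)$ over level $j$. Then $|\partial_x^nb^j|\lesssim2^{(n-1)j}\Psi_jh$.

In $P_k\partial_l(b_lw)$, the terms $b^j\tilde w_k$ with $j\le k$ contribute $O(K_k*(V_k|\tilde w_k|))$. In every other term either $j>k$, or $b^j$ may be localized to frequencies $\gtrsim2^k$. These other terms have $L^{4/3}$ norm
$$\lesssim\sum_j2^{-|k-j|}\|\Psi_j\|_{L^4}\|h\|_{L^4}\|w\|_{L^4}.$$
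The same decomposition, applied to the smooth coefficient $\mathcal A$, gives $\sum_k\|[P_k,\mathcal L]w\|_2^2\lesssim\|w\|_2^2$. With the Littlewood–Paley inequality we conclude that
$$\mathcal Lw_k=O\big(K_k*(V_k|\tilde w_k|)\big)+G_k',\qquad\Big(\sum_k\|G'_k\|^2_{L^{4/3}+L^1_tL^2_x}\Big)^{1/2}\lesssim\|G\|_{L^{4/3}}+\epsilon^2\|w\|_S .$$

Test this equation against $\overline{|w_k|}$, and against free waves on the intervals of a partition, as in Proposition 5.2. Corollary 6.2 (iii) gives
$$\|w_k\|_*\lesssim\|w_k(0)\|_2+\epsilon^2\sum_{|m-k|\le3}\|w_m\|_*+\|G_k'\|_{L^{4/3}+L^1_tL^2_x}.$$
Square and sum in $k$. Since $\|w\|_S^2\lesssim\sum_k\|w_k\|_*^2<\infty$, the lemma follows. ∎

**Proposition 7.2.** *Let $u,u'$ satisfy* (H), *and let $\|u(0)-u'(0)\|_2\le\epsilon/4$. Then*
$$\|u-u'\|_{L^\infty_tL^2_x}\lesssim\|u(0)-u'(0)\|_2 .$$

*Proof.* Take any $K\ge1$ with $\|u(0)-u'(0)\|_2\le\epsilon2^{-K}$. Let $v,v'$ be the two heat flows at time $s_K$. By (3.5), $\|v-v'\|_2\lesssim\epsilon2^{-K}$ at $t=0$.

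Assume that $\|v-v'\|_S\le\epsilon^{1/2}2^{-K}$ on $[0,T']$. Since $|\nabla v|+|\nabla v'|\lesssim\epsilon2^K$, the two maps are uniformly close. So $w=\exp_v^{-1}v'$ is well defined.

Consider the map $(y,y')\mapsto\exp_y^{-1}y'$. Up to errors $O(|y-y'|^2)$, its covariant derivative in $y$ is $-\mathrm{Id}$ and its derivative in $y'$ is parallel transport. Its covariant Hessian is $O(|y-y'|)$. Parallel transport commutes with $J$. Therefore
$$|(D_t-iD_lD_l)w|\lesssim|w|\big(|\nabla v|^2+|\nabla v'|^2\big)+|w|^2\big(|\tau|+|\tau'|\big)+|Z|+|Z'|,$$
where primes refer to $v'$. Lemma 7.1 and Corollary 6.2 give
$$\|w\|_S\lesssim\epsilon2^{-K}+\epsilon^2\|w\|_S+\epsilon2^K\|w\|_S^2 .$$
Thus $\|w\|_S\lesssim\epsilon2^{-K}$. By continuity in $T'$ this holds on $[0,T]$.

By (3.1), $\|u-u'\|_{L^\infty_tL^2_x}\lesssim\epsilon2^{-K}$. Take $K$ as large as allowed. If the data agree, let $K\to\infty$. ∎

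### 7.2. Proof of Theorem 1.2

Put $\epsilon_*=\epsilon^4/4$. We use the following observation.

(∗) *Let $u$ be a weak solution of energy at most $E$ on a one-sided neighborhood of $t_0$. Suppose that $\limsup_{t\to t_0}E(u(t))\le E(u(t_0))+\epsilon_*$. Then every sufficiently large dilation of $u$ satisfies* (H) *on a smaller closed one-sided neighborhood of $t_0$.*

Indeed, after dilation $\|P_{\rm hi}\nabla u(t_0)\|_2^2\le\epsilon^4/4$. The function $\|P_{\rm lo}\nabla u(t)\|_2$ is continuous in $t$. So near $t_0$ we have $\|P_{\rm hi}\nabla u(t)\|_2^2\le\frac34\epsilon^4+o(1)$.

Now let $u,u'$ be as in Theorem 1.2. The set of $t$ such that $u=u'$ on $[0,t]$ is closed, by continuity in $L^2$. It is open to the right, by (1.3), (∗) and Proposition 7.2. So $u=u'$. ∎

### 7.3. Proof of Theorem 1.1

We use the classical local theory [5, 16]. Data in $\mathcal H_Q$ give a solution in $C_t\mathcal H_Q$ which conserves energy, and which continues as long as $\|u-Q\|_{H^3}$ stays bounded.

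**Step 1. Classical solutions persist under (H).** Apply Proposition 7.2 to $u$ and $u(\cdot+t')$, and let $t'\to0$. This gives $\|\partial_tu(t)\|_2\lesssim\|\partial_tu(0)\|_2$.

Integration by parts gives $\|\nabla^2u\|_2^2\lesssim\|\partial_tu\|_2^2+\|\nabla u\|_4^4$. By (H), $\|\nabla u\|_4^4\lesssim1+\epsilon^2\|\nabla^2u\|_2^2$. So $u-Q$ is bounded in $H^2$.

Differentiate (1.1) covariantly three times, and write $\psi=\partial_xu$. The commutator terms are bounded by
$$|\psi|^2|D^2\psi|+|\psi||D\psi|^2+|\psi|^3|D\psi|+|\psi|^5 .$$
With the $H^2$ bound this gives
$$\frac d{dt}\|D^2\psi\|_2\lesssim_{u(0)}\big(1+\|\psi\|_\infty^2\big)\big(1+\|D^2\psi\|_2\big).$$
The Brezis–Gallouët inequality [4] gives $\|\psi\|_\infty^2\lesssim_{u(0)}\log(2+\|D^2\psi\|_2)$. So the $H^3$ norm stays bounded.

**Step 2. Local existence.** After a dilation, $\|P_{\rm hi}\nabla u_0\|_2\le\epsilon^2/4$. Let $u^m$ be the classical solution with datum $\pi(P_{\le m}u_0)\in\mathcal H_Q$. Its energy is conserved, and (1.2) gives $\|P_{\rm lo}\nabla\partial_tu^m\|_2\lesssim\epsilon^8$. So for large $m$ it satisfies (H), with $E=E(u_0)+1$, as long as it exists and $t\le\epsilon^4$. By Step 1 it exists on $[0,\epsilon^4]$.

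By Proposition 7.2, $u^m-u\to0$ in $C_tL^2$ for some map $u$ which obeys the bounds in (H). By (3.5) the heat flows converge. By Corollary 6.2 (iv), the heat flow $v(s)$ of $u$ solves (1.2) with an error $O(\sqrt s)$ in $L^{4/3}$. Since $\nabla v(s,t)\to\nabla u(t)$ in $L^2$ for each $t$, the map $u$ is a weak solution. By Corollary 6.2 (v), it is continuous in $H^1_Q$ and has constant energy.

**Step 3. Continuation.** By Theorem 1.2 there is a maximal continuous solution, defined on some $[0,T_1)$. By (∗) and Corollary 6.2, its energy is constant and $\nabla u\in L^4_{\rm loc}L^4_x$.

Suppose that $T_1<\infty$. Then $u(t)$ converges in $L^2$, and weakly in $H^1$, to some $u(T_1)\in H^1_Q$. If $E(u(T_1))\ge E(u_0)-\epsilon_*$, then (∗) and Corollary 6.2 show that $u$ is continuous up to $T_1$. Step 2 then extends it, a contradiction. So the energy drops by more than $\epsilon_*$.

We restart from $u(T_1)$. After at most $E(u_0)/\epsilon_*$ restarts we obtain a global weak solution with non-increasing energy and with properties 1 and 2. It is unique by Theorem 1.2.

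Finally let $u_0\in\mathcal H_Q$. The classical solution coincides with $u$ as long as it exists. By (∗) and Step 1, it cannot cease to exist before $T_1$. This proves property 3. ∎
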